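\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sym}{\mathbb S}
\newcommand{\mR}{\mathcal R}
\newcommand{\mO}{\mathcal O}
\newcommand{\mT}{\mathcal T}
\newcommand{\mD}{\mathcal D}
\newcommand{\mY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\introsec}[1]{\par\refstepcounter{subsection}\bigskip\noindent\textit{\thesubsection.\ #1.}\quad\ignorespaces}
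\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}\ }

\begin{document}
\title{Renormalization Group for the Navier--Stokes Equations:\\ Chaotic Attractors and Universal Spontaneous Stochasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove spontaneous stochasticity of the velocity field, including existence and universality of the limit, for the three-dimensional Navier--Stokes equations with a suitable scale-invariant force in $L^1_tL^2_x$. The fluid starts from rest. Under any sufficiently nondegenerate additive noise of amplitude $\eps$, every martingale Leray solution converges in law as $\eps\to0$, without subsequences and at a polynomial rate. The limit is an atomless probability measure on Leray solutions of the deterministic problem. It depends neither on the noise nor on the way the force is cut off at small scales. The proof identifies this law as the fixed point of a renormalization group (RG), carried by a hyperbolic chaotic attractor. The main step is a realization theorem: any bounded smooth planar map fixing the origin can be made the leading part of the RG operator, on a ball that contains the rescaled states of \emph{all} Leray solutions.
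\end{abstract}

\tableofcontents

\section{Introduction}

\introsec{Spontaneous stochasticity}
Lorenz \cite{Lorenz} argued that, in a flow with infinitely many active scales, an error of vanishing size can reach the largest scales in finite time. The modern form of this idea concerns the limit in which a noise and a small-scale cutoff are removed. As formulated in \cite{MM}, it consists of four assertions. The laws of the solutions converge (\emph{convergence}). The limit is random (\emph{stochasticity}). Its realizations solve the deterministic equations (\emph{spontaneity}). It does not depend on how the limit is taken (\emph{universality}). Numerical evidence can be found in \cite{TBM,BMEG}.

The proposed explanation is dynamical. A change of scale defines an RG operator, which is chaotic in the absence of noise and has an attracting fixed point at the level of probability laws \cite{MR2,MM}. Considera and Mailybaev \cite{CM} built a rigorous RG on Wiener space. They conjectured that an RG theory allowing for chaotic attractors would lead to a rigorous theory of spontaneous stochasticity for singular differential equations.

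Universal limits are known for ordinary differential equations with an isolated singularity \cite{BB,EB,DMR}, for solvable lattice models with linear interactions \cite{MR1,MR2}, and for particles in the Kraichnan flow \cite{LJR}. For the Navier--Stokes equations, the known results concern non-uniqueness. Following \cite{JS,Vishik}, Albritton, Bru\'e and Colombo \cite{ABC} constructed distinct Leray solutions with zero datum and the same force in $L^1_tL^2_x$. Unforced examples appear in \cite{HWY,HQSZ} and stochastic ones in \cite{BJLZ,HZZ}. These works do not identify the law selected by a vanishing noise, and for rough equations no such law need exist \cite{GGS}.

In this paper we establish the four assertions, and their RG explanation, for the three-dimensional Navier--Stokes equations with a force in the class of \cite{ABC}.

\introsec{A prototype on the circle}
Let $\theta_n\in\R/2\pi\Z$ describe the state at the $n$-th scale, where large $n$ means small scale, and suppose that
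\[
\theta_{n-1}=d\,\theta_n+\eps a_n\xi_n,\qquad n\ge1.
\]
Here $d\ge2$ is an integer, $a_n>0$, and each $\xi_n$ is a standard Gaussian variable independent of the smaller scales. For $\eps=0$ there is a continuum of solutions. For $\eps>0$ we have
\[
|\E e^{ik\theta_0}|\le\exp(-k^2d^{2n-2}\eps^2a_n^2/2)\qquad\text{for every }n .
\]
If $d^na_n\to\infty$, then $\theta_0$ is uniformly distributed, however small $\eps$ is. This is a variant of Tsirelson's equation \cite{Yor}, and the same mechanism drives \cite{MR1,DMR}. Our task is to build it into the Navier--Stokes equations in such a way that no weak solution can avoid it.

\introsec{Main results}
Consider, on $\R^3$,
\begin{equation}\label{NS}
du+(u\cdot\nabla u+\nabla p-\Delta u)\,dt=f\,dt+\eps\,dW,\qquad \dv u=0 .
\end{equation}
Leray solutions are required to satisfy the strong energy inequality, as in \cite{Leray}. For $\eps>0$ they need not be functions of $W$; see Definition~\ref{def:leray}.

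\begin{definition}
A \emph{noise of order $s$} is a Wiener process $W$ with values in the divergence-free fields of $H^4(\R^3)$ that has the following property. The Cameron--Martin space $\mathcal H$ of $W(1)$ contains all smooth divergence-free $h$ supported in some fixed ball about the origin, and $\|h\|_{\mathcal H}\le C\|h\|_{H^s}$ for these $h$.
\end{definition}

For $s\ge6$, an example is the cylindrical Wiener process on the divergence-free fields of $H^s_0$ of a ball, plus any independent divergence-free $H^4$-valued Wiener process. No scale invariance of $W$ is assumed.

Let $\mD$ be the space of smooth, compactly supported, divergence-free fields. Let $X$ be its closure in the norm $\|v\|=\max\{\|v\|_2,\|v\|_\infty\}$. The \emph{$d$-adic solenoid} is the set of $(\alpha_n)\in(\R/2\pi\Z)^\Z$ with $\alpha_{n-1}=d\alpha_n$.

\begin{theorem}[The RG attractor]\label{thm:A}
For every $s\ge6$ there are numbers $\Lambda>1$ and $\eta>0$, an integer $d\ge2$, and a force $f$, smooth for $t>0$ and supported in $\{|x|\le C\sqrt t\}$, with
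\[
f(t,x)=\Lambda^3f(\Lambda^2t,\Lambda x),\qquad \|f(t)\|_2\le Ct^{-3/4},
\]
such that the following holds. Associate with a velocity field $u$ its rescaled states
\begin{equation}\label{states}
v_n=\eta^{-1}\Lambda^{-n}u(\Lambda^{-2n},\Lambda^{-n}\,\cdot\,).
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item \textbf{Global reduction.} There are a closed ball $B\subset X$ and a smooth map $\mR:B\to B$ such that $u\mapsto(v_n)_{n\in\Z}$ is a bijection from the set of all Leray solutions on $[0,\infty)$, with $\eps=0$ and $u(0)=0$, onto the set of sequences in $B$ with $v_{n-1}=\mR v_n$.
\item \textbf{Chaotic attractor.} There is an open set $\mT\subset B$ with $\overline{\mR(\mT)}\subset\mT$. The orbits $(v_n)_{n\in\Z}$ contained in $\mT$ form a set homeomorphic to the $d$-adic solenoid, and rescaling by $\Lambda$ acts on it as the shift.
\item \textbf{Attracting fixed point.} There is an atomless probability measure $\mu_*=\mR_\#\mu_*$ on $\mT$. Moreover, there is a plane in $X$ such that $\mR^n_\#\nu\to\mu_*$ weakly for every probability measure $\nu$ on $\mT$ whose conditional laws along the translates of this plane have densities.
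\end{enumerate}
\end{theorem}

By (i), the stationary orbit with marginal $\mu_*$ defines a law $\mathbb P_*$ on deterministic Leray solutions starting from rest. It is invariant under rescaling by $\Lambda$. Since $u(t)$ determines all later states, the law of $u(t)$ under $\mathbb P_*$ has no atoms for any $t>0$. We write $\dist$ for the bounded-Lipschitz distance between probability measures.

\begin{theorem}[Universal spontaneous stochasticity]\label{thm:B}
The force in Theorem~\ref{thm:A} can be chosen so that, for some $\kappa>0$, the following holds for every noise $W$ of order $s$ and every $0<\eps\le1$. The constant $C$ depends only on $f$ and the law of $W$.
\begin{enumerate}[label=(\roman*)]
\item \textbf{Zero-noise limit.} Let $u^\eps$ be any martingale Leray solution of \eqref{NS} on $[0,1]$, with deterministic datum $u_0^\eps$ and force $f^\eps$ satisfying
\[
\|u^\eps_0\|_2+\|f^\eps-f\|_{L^1L^2}\le\eps,\qquad f^\eps=f\quad\text{for }t\ge\eps^3 .
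\]
Then, as laws on $L^2((0,1)\times\R^3)$,
\[
\dist(\Law u^\eps,\mathbb P_*)\le C\eps^\kappa .
\]
\item \textbf{Uniqueness in law.} For datum $0$ and force $f$, there is a $\sigma(W)$-measurable time $\tau\in(0,1]$, with $\mathbb P(\tau<1)\le C\eps$, such that the law of $(W,u\mathbf 1_{[0,\tau]})$ is the same for all martingale Leray solutions.
\end{enumerate}
\end{theorem}

In (i) one may take $u_0^\eps=0$ and $f^\eps=f$. One may also switch the force off smoothly for $t\le c\eps^4$, so that all deterministic data of the approximating problems are smooth.

Let us describe the proof. A very small copy of the unstable vortex of \cite{ABC} senses the ambient velocity at one point, amplifies it, and returns a point stress to the fluid. We show that networks of such \emph{devices} compute all polynomials. This prescribes the RG operator on a ball of smooth states. Weak solutions are controlled by a separate estimate, whose radius depends only on the energy cost of the force. The two fit together because all but the last layer of a network can be shrunk until its cost is negligible. The radius is therefore known before the computation is designed.

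\introsec{Scope and related work}
The viscosity is fixed throughout. The infinite range of scales is supplied by the force, which is constructed for this purpose, depends on $s$, and is singular at the space-time origin. We do not treat the inviscid limit with smooth forcing, which is the form of the hypothesis relevant to developed turbulence. Our RG acts on velocity fields and their laws, and does not use the white noise calculus of \cite{CM}.

The closest earlier result is that of Drivas, Mailybaev and Raibekas \cite{DMR}. For homogeneous ordinary differential equations, they derive a universal random continuation from a physical measure of the renormalized flow. To our knowledge, no result of this type was available for the Navier--Stokes equations.

Prescribed finite-dimensional dynamics have been realized in other fluid models \cite{Vak,TdL}, and positive entropy for forced flows on tori is obtained in \cite{chaos}. These works concern long-time dynamics rather than the selection problem. The idea of building circuits out of a fluid comes from Tao \cite{Tao}. A stress induced by a uniform velocity is the anisotropic kinetic alpha effect of \cite{FSS}. Apart from classical theory, the only result we import is the linear instability stated in Theorem~\ref{thm:ABC}.

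\introsec{Organization of the paper}
Section~\ref{sec:pre} recalls mild and weak solutions. Section~\ref{sec:RG} defines the RG operator, bounds all Leray solutions, and states the realization theorem. Sections~\ref{sec:dev} and~\ref{sec:net} prove that theorem. Theorem~\ref{thm:A} is proved in Section~\ref{sec:att} and Theorem~\ref{thm:B} in Section~\ref{sec:noise}.

\section{Preliminaries}\label{sec:pre}

\subsection{Mild solutions}
Let $\Pi$ be the Leray projector, with symbol $\Pi_\xi$, and let $X_\C$ be the complexification of $X$. Put $a\odot b=a\otimes b+b\otimes a$ and $\mO_t=-e^{t\Delta}\Pi\dv$. The Oseen kernel estimates \cite{Tsai} give
\begin{equation}\label{oseen}
\|\mO_tG\|_q\le Ct^{-\frac12-\frac32(\frac1p-\frac1q)}\|G\|_p,\qquad1\le p\le q\le\infty .
\end{equation}
Given $g\in C([t_0,t_1];X_\C)$ and $b\in L^4_tL^\infty_x$, consider
\begin{equation}\label{mild}
v(t)=g(t)+\int_{t_0}^t\mO_{t-t'}(b\odot v+v\otimes v)\,dt' .
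\end{equation}
Unless stated otherwise, $g=e^{(t-t_0)\Delta}v(t_0)$.

We use the standard consequences of \eqref{oseen} and the contraction principle. Solutions in $C_tX_\C$ are unique and continue as long as they are bounded. If a solution has norm at most $M$, then solutions exist, are bounded, and depend holomorphically on $(g,b)$ in a ball about the given data. The radius of this ball depends only on $M$, $\|b\|_{L^4L^\infty}$ and $t_1-t_0$. Cauchy's estimates then bound all derivatives with respect to the data.

We write $S_\lambda v=\lambda v(\lambda\,\cdot)$ for fields, and $(S_\lambda u)(t,x)=\lambda u(\lambda^2t,\lambda x)$ for time-dependent fields. Since $\|e^{t\Delta}v\|_\infty\le(8\pi t)^{-3/4}\|v\|_2$, we have
\begin{equation}\label{heat}
\|S_\lambda e^{(\lambda^2-1)\Delta}\|_{X\to X}\le\lambda^{-1/2},\qquad\lambda\ge2 .
\end{equation}

\subsection{Point stresses}
Let $\Sym$ be the space of symmetric traceless $3\times3$ matrices, and let $G^\circ$ denote the traceless part of $G$. The field generated by a point stress $A$ is $E_tA=\mO_t(A\delta_0)$. It depends only on $A^\circ$, lies in every $H^k$, is odd in $x$, and satisfies
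\begin{equation}\label{Escale}
(E_{r^2t}A)(rx)=r^{-4}(E_tA)(x).
\end{equation}

\begin{lemma}\label{lem:L}
There is $x_*\in\R^3$ such that the map $L:\Sym\to\R^3$, $LA=(E_1A)(x_*)$, is onto.
\end{lemma}
\begin{proof}
Up to a positive factor, $\nabla E_1A(0)=\int(\Pi_\xi A\xi)\otimes\xi\,e^{-|\xi|^2}d\xi$. By rotation equivariance this equals $c_0A$. Contracting with $A$ gives $\int|\Pi_\xi A\xi|^2e^{-|\xi|^2}d\xi$, so $c_0>0$. The map $A\mapsto Ax$ is onto for $x\ne0$. Hence any small $x_*\neq0$ works.
\end{proof}

\subsection{Leray solutions}

\begin{definition}\label{def:leray}
Let $u_0\in L^2$ and $z\in C([0,T];H^2)$ be divergence-free, with $z(0)=0$, and let $f\in L^1L^2$. A \emph{Leray solution driven by $z$} is a field $u\in C_{\rm w}L^2\cap L^2H^1$ such that
\[
u(t)=e^{t\Delta}u_0+\int_0^te^{(t-t')\Delta}\Pi f\,dt'+z(t)+\int_0^t\mO_{t-t'}(u\otimes u)\,dt',
\]
and such that $w=u-z$ satisfies
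\begin{equation}\label{energy}
\tfrac12\|w(t)\|_2^2+\int_{t_0}^t\|\nabla w\|_2^2\le\tfrac12\|w(t_0)\|_2^2+\int_{t_0}^t\big(\langle f,w\rangle+\langle u\cdot\nabla w,z\rangle\big)
\end{equation}
for all $t\ge t_0$, both for $t_0=0$ and for almost every $t_0>0$. The deterministic case is $z=0$.

A \emph{martingale Leray solution} of \eqref{NS} is a process $u$, adapted to a filtration for which $W$ is a Wiener process, that is almost surely a Leray solution driven by $z(t)=\eps\int_0^te^{(t-t')\Delta}dW$.
\end{definition}

Such solutions are obtained from Leray's mollified equations by passing to a limit in law; compare \cite{Leray,FR}. Their construction plays no role below.

We use weak--strong uniqueness in the following form. Suppose that \eqref{energy} holds from $t_0$, and that $\tilde u\in C_tL^2\cap L^2_tL^\infty$ solves the same equation starting from $u(t_0)$. Then $u=\tilde u$. This is Serrin's argument \cite{Serrin}, applied to $u-z$ and $\tilde u-z$. The terms containing $z$ cancel, and $\delta u=u-\tilde u$ satisfies
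\[
\tfrac12\|\delta u(t)\|_2^2+\int_{t_0}^t\|\nabla\delta u\|_2^2\le\int_{t_0}^t\|\tilde u\|_\infty\|\delta u\|_2\|\nabla\delta u\|_2 ,
\]
so Gronwall's lemma applies.

\section{The RG operator}\label{sec:RG}

\subsection{Programs and scale-invariant forces}
A \emph{program} is a real divergence-free field $b(t,x)$, compactly supported in space-time and smooth apart from finitely many jumps in time. A smooth program solves the Navier--Stokes equations with force
\[
f_b=\partial_tb-\Delta b+b\cdot\nabla b,
\]
and $u=b+v$ is another solution exactly when $v$ solves \eqref{mild}. The \emph{cost} of a program is
\[
\Gamma(b)=\operatorname{Var}(b;L^2)+\|\Delta b-b\cdot\nabla b\|_{L^1L^2}+\|b\|_{L^2L^2}^{1/3},
\]
where $\operatorname{Var}$ is the total variation in time. The cost is subadditive for programs with disjoint time supports, and
\begin{equation}\label{cost}
\Gamma(S_{1/\ell}b)=\ell^{1/2}\Gamma(b).
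\end{equation}

Let $\Lambda\ge4$, let $\eta>0$, and let $b$ be a smooth program supported in $1<t<3$. The force associated with $b$ is
\begin{equation}\label{force}
f=f_{\mathbf b},\qquad\mathbf b=\sum_{n\in\Z}S_{\Lambda^n}b .
\end{equation}
It has the scaling, support and integrability properties listed in Theorem~\ref{thm:A}. If $\Gamma(b)\le\gamma$, then $\mathbf b=0$ on $[\frac14,1]$, and summing geometric series gives
\[
\|f\|_{L^1(0,1;L^2)}\le\gamma,\qquad\|\mathbf b\|_{L^2(0,1;L^2)}\le\gamma^3 .
\]

\begin{definition}
The \emph{RG operator} is $\mR v_0=\eta^{-1}S_\Lambda[v(\Lambda^2)]$, where $v$ solves \eqref{mild} on $[1,\Lambda^2]$ with $v(1)=\eta v_0$.
\end{definition}

\subsection{A bound for all Leray solutions}
The energy inequality gives $\|u(1)\|_2\le C\gamma$. We need the much smaller bound $C\gamma^6$, which matches the size of the signals produced by our devices. The proof uses Schonbek's Fourier splitting \cite{Sch}.

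\begin{proposition}\label{prop:apriori}
There are absolute constants $\gamma_0,C_*$ with the following property. Let $f$ be given by \eqref{force}, with $\Gamma(b)\le\gamma\le\gamma_0$. Let $u$ be a Leray solution driven by $z$, with force $f+f'$, where $f'=0$ for $t\ge\frac14$ and
\[
\|u_0\|_2+\|f'\|_{L^1L^2}+\sup_{t\le1}\|z(t)\|_{H^2}\le\gamma^6 .
\]
Then $u(1)\in X$ and $\|u(1)\|\le C_*\gamma^6$. After time $1$, $u$ agrees with the mild solution for as long as the latter exists.
\end{proposition}

\begin{proof}
We work on $[0,1]$. Inequality \eqref{energy} and Gronwall's lemma give $\|u\|_{L^\infty L^2}+\|\nabla u\|_{L^2L^2}\le C\gamma$. Subtracting the equation for $\mathbf b$, we get
\begin{equation}\label{duh}
u=\mathbf b+z'+\int_0^t\mO_{t-t'}(u\otimes u-\mathbf b\otimes\mathbf b)\,dt',
\end{equation}
where $z'$ collects the contributions of $u_0$, $f'$ and $z$. We have $\|z'\|_2\le C\gamma^6$ on $[0,1]$ and $\|z'\|\le C\gamma^6$ on $[\frac12,1]$.

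\step{Total stress}
Let $D=\|u\|^2_{L^2L^2}+\gamma^6$. The stress in \eqref{duh} has $L^1_{t,x}$ norm at most $D$. By Young's inequality in time, the Fourier transform of the integral in \eqref{duh} has $L^2_t$ norm at most $CD$ at each frequency. Splitting frequencies at $|\xi|=r$ gives
\[
D\le C\gamma^6+Cr^3D^2+C\gamma^2r^{-2}.
\]
The choice $r^3=1/(2CD)$ yields $D\le C\gamma^6+C\gamma^2D^{2/3}$. Hence $D\le C\gamma^6$.

\step{Regularity}
Choose $t_0\in(\frac14,\frac12)$ from which \eqref{energy} holds and at which $\|u(t_0)\|_{H^1}\le C\gamma$. For small $\gamma$, a contraction in the norm $\sup_t(\|u\|_2+(t-t_0)^{1/4}\|u\|_\infty)$ gives a solution on $[t_0,1]$ of norm at most $C\gamma$. By weak--strong uniqueness, $u$ equals this solution and its continuation. In particular, $\|u\|\le C\gamma$ on $[\frac34,1]$.

\step{Final bound}
For $t\in(\frac34,1]$, split the integral in \eqref{duh} at $t_1=\frac12(t+\frac34)$. By \eqref{oseen},
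\[
\|u(t)\|\le C\gamma^6+CD(t-t_1)^{-2}+C\gamma\sup_{[t_1,t]}\|u\| .
\]
Thus $M=\sup_{3/4\le t\le1}(t-\frac34)^2\|u(t)\|$ satisfies $M\le C\gamma^6+C\gamma M$, and the claim follows.
\end{proof}

\subsection{The realization theorem}
Put $x_0=\sqrt2\,x_*$ and define
\[
H=S_\Lambda e^{(\Lambda^2-1)\Delta},\qquad\Phi v=(e^\Delta v)(x_0),\qquad\mathcal EA=S_\Lambda\big[(E_{\Lambda^2-2}A)(\cdot-x_0)\big].
\]
Thus $\Phi$ reads the velocity at the point $(2,x_0)$, and $\mathcal E$ is the rescaled effect of a stress applied there. Let $\phi:X\to\R^2$ consist of the first two components of $\Phi$, so that $\|\phi\|\le1$.

As $\Lambda\to\infty$, \eqref{Escale} gives $\Lambda^3\mathcal E\to E_1$ and $\Lambda^3\Phi\mathcal E\to L/4$. By Lemma~\ref{lem:L}, there are absolute constants $\Lambda_0\ge4$ and $C_0\ge1$ such that, for each $\Lambda\ge\Lambda_0$, some linear map $T_0:\R^2\to\Sym$ satisfies
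\[
\phi\,\iota=I,\qquad\|\iota\|\le C_0,\qquad\text{where }\iota=\mathcal ET_0 .
\]
Let $B_R$ be the closed ball of radius $R$ in $X$. The $C^2$ norm of a map is the largest of the supremum norms of the map and of its first two derivatives.

\begin{theorem}[Global realization]\label{thm:real}
Let $\Lambda\ge\Lambda_0$ and $\delta>0$. Let $F:\R^2\to\R^2$ be smooth, with finite $C^2$ norm, $|F|\le1$ and $F(0)=0$. Then there are $\eta>0$, $R\ge2C_0$, $\gamma\le\gamma_0$ and a smooth program $b$ supported in $1<t<3$ such that
\[
\Gamma(b)\le\gamma,\qquad C_*\gamma^6\le R\eta,\qquad\|\mR-H-\iota\circ F\circ\phi\|_{C^2(B_R)}\le\delta .
\]
The solutions that define $\mR$ on $B_R$ are uniformly bounded in $C([1,\Lambda^2];X)$.
\end{theorem}

By Proposition~\ref{prop:apriori}, the middle inequality places the rescaled states of every Leray solution in the ball on which $\mR$ is known.

\section{Vortex devices}\label{sec:dev}

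\subsection{The amplifier}
The following is \cite[Theorem~1.3(A)]{ABC}. For the lower bound on the growth rate, see \cite[Theorem~2.1 and the sentence following it]{ABC2}. We only use that $\operatorname{Re}\alpha>\frac12$.

\begin{theorem}[Albritton--Bru\'e--Colombo]\label{thm:ABC}
There are $\bar U\in\mD$, a number $\alpha\in\C$ with $\operatorname{Re}\alpha\ge10$, and a nonzero divergence-free $\varphi_0\in\bigcap_kH^k$ such that $y=t^{\alpha-1/2}\varphi_0(x/\sqrt t)$ solves
\[
\partial_ty=\Delta y-\Pi\dv(\bar b\odot y),\qquad\bar b=t^{-1/2}\bar U(x/\sqrt t).
\]
\end{theorem}

As in \cite{ABC2}, we separate an inner and an outer flow. If $w$ solves \eqref{mild} without a program, then $v=w+y$ solves it with the program $b$ when
\begin{equation}\label{inner}
\partial_ty=\Delta y-\Pi\dv\big(b\odot y+y\otimes y+b\odot w+w\odot y\big).
\end{equation}
Take $b=\bar b$ on $[1,4]$, and define $\Psi(y(1),w)=S_2[y(4)]$. This map is holomorphic for small $y(1)\in X_\C$ and small $w\in L^\infty_{t,x}$, so
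\begin{equation}\label{Psi}
\Psi(y,w)=Ky+Jw+O(\|y\|^2+\|w\|_\infty^2).
\end{equation}
Here $Jw$ depends only on the values of $w$ on a compact set. We write $\Psi(y)=\Psi(y,0)$.

For $t>0$, the operator $\mO_t$ is compact from bounded functions supported in a fixed ball into $X$. Duhamel's formula therefore shows that $K-S_2e^{3\Delta}$ is compact. By \eqref{heat}, the essential spectral radius of $K$ is less than $1$. Since $K\varphi_0=4^\alpha\varphi_0$, the spectral radius $\rho$ of $K$ exceeds $2$.

Let $V$ be the span of the eigenvectors whose eigenvalues have modulus $\rho$. It is finite-dimensional. Put $U=\rho^{-1}K|_V$, and give $V$ a norm $|\cdot|$ preserved by $U$. Negative powers of $K$ always refer to $K|_V$. The leading terms in the Jordan form give an integer $p_0\ge0$ and a nonzero operator $N_0:X_\C\to V$ such that
\begin{equation}\label{jordan}
\|a_m^{-1}K^m-U^mN_0\|\to0,\qquad a_m=(1+m)^{p_0}\rho^m .
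\end{equation}
The powers of $U$ return arbitrarily close to $I$ in both directions. We fix $m_i\to\infty$ with $U^{m_i}\to I$, and set
\[
q=\rho/2>1,\qquad\eta_i=(2^{m_i}/a_{m_i})^{3/4}\to0 .
\]
Both $U$ and $N_0$ preserve real vectors.

\begin{lemma}\label{lem:Y}
There is a holomorphic map $\mY$, from a ball about $0$ in $V$ to $X_\C$, such that $\mY(\zeta)=\zeta+O(|\zeta|^2)$ and $\Psi(\mY(K^{-1}\zeta))=\mY(\zeta)$.
\end{lemma}
\begin{proof}
Choose an equivalent norm in which $\|K\|\le\rho^{5/4}$. In this norm $\Psi$ is $\rho^{3/2}$-Lipschitz near $0$. Put $\mY_n(\zeta)=\Psi^n(K^{-n}\zeta)$. Since $\mY_{n+1}(\zeta)=\Psi(\mY_n(K^{-1}\zeta))$, induction gives $\|\mY_{n+1}(\zeta)-\mY_n(\zeta)\|\le C\rho^{-n/2}|\zeta|^2$ for small $\zeta$. Let $\mY=\lim\mY_n$.
\end{proof}

\subsection{The response of a device}
Choose a program $b_-$ supported in $0\le t\le1$ and a program $b_+$ supported in $1\le t\le3$. The \emph{device} with $m$ stages is
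\[
b^{(m)}=S_{2^m}b_-+\bar b\,\mathbf 1_{[4^{-m},1]}(t)+b_+ .
\]
By \eqref{cost}, $\Gamma_\pm=\sup_m\Gamma(b^{(m)})$ is finite. We also put $b^{(\infty)}=\bar b\,\mathbf 1_{(0,1]}+b_+$.

\begin{lemma}\label{lem:decay}
There is $\delta_0>0$ with the following property. Let $y$ solve \eqref{inner} with $y(0)=0$, where $b=0$ for $t>3$. Suppose that $T\ge6$, that $T^{3/4}\|w\|_\infty\le\delta_0$, and that
\[
\sup_{t\le6}\|y\|_2+\sup_{1\le t\le6}\|y\|_\infty+\|b\odot(y+w)\|_{L^1_{t,x}}\le\delta\le\delta_0 .
\]
Then $y$ exists up to time $T$, and $t^{5/4}\|y\|_2+t^2\|y\|_\infty\le C\delta$ on $[1,T]$.
\end{lemma}
\begin{proof}
Let $M(t)$ be the supremum of the last expression over $[1,t]$. For $t\ge6$, split Duhamel's integral at $t/2$. On $[0,t/2]$, the first three stresses in \eqref{inner} have $L^1L^1$ norm at most $C(\delta+M^2)$. The last has $L^1L^2$ norm at most $C\|w\|_\infty(\delta+M)$. On $[t/2,t]$ use \eqref{oseen} with $p=q$. This gives
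\[
M\le C\delta+CM^2+Ct^{3/4}\|w\|_\infty(\delta+M),
\]
and a continuity argument finishes the proof.
\end{proof}

For small $\zeta\in V$, let $Y$ be the solution of \eqref{inner}, with $b=b^{(\infty)}$ and $w=0$, such that $(S_{2^{-n}}Y)(1)=\mY(K^{-n}\zeta)$ for all $n\ge0$. We have $\|Y(t)\|_2\le C|\zeta|t^{1/4}$ for $t\le1$, and Lemma~\ref{lem:decay} applies for every $T$. Hence
\begin{equation}\label{sigma}
\sigma(\zeta)=\int_0^\infty\!\!\int_{\R^3}\big(b^{(\infty)}\odot Y+Y\otimes Y\big)^\circ dx\,dt
\end{equation}
is holomorphic on a ball $|\zeta|<r_\sigma$, where $r_\sigma$ is small and depends on $b_+$. This integrated stress is the usual coefficient in the long-time asymptotics of decaying flows \cite{FM}.

Let $J_-w$ be the part of $y(1)$ that is linear in $w$, when \eqref{inner} is solved with $b=b_-$ and $y(0)=0$. Regarding $c\in\C^3$ as a constant field, put
\[
Nc=N_0J_-c+\sum_{j\ge0}2^jK^{-1-j}N_0Jc\in V .
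\]
The series converges because $\rho>2$. For $k\in\Z$ and $\lambda>0$, define
\begin{equation}\label{elem}
\sigma_{k,\lambda}(c)=\lambda^3\sigma(\lambda q^kU^kNc),\qquad\text{on the domain }\ \lambda q^k|Nc|<r_\sigma .
\end{equation}

\begin{proposition}\label{prop:device}
Let $(g_i)$ be bounded in $X_\C$. Suppose that $(e^{t\Delta}g_i)(x)\to c$ as $i\to\infty$ and $(t,x)\to(0,0)$, where $c$ lies in the domain of $\sigma_{k,\lambda}$. Let $v$ solve \eqref{mild} with
\[
v(0)=\eta_ig_i,\qquad b=S_{1/\ell}b^{(m)},\qquad m=m_i+k,\qquad\ell=\lambda\eta_i^{1/3}.
\]
Fix $t>0$. For large $i$, the solution exists on $[0,t]$ with $\|v\|\le1/\eta_i$, and
\[
\eta_i^{-1}v(t)-e^{t\Delta}g_i\to E_t\sigma_{k,\lambda}(c)\quad\text{in }X_\C .
\]
\end{proposition}

\begin{proof}
Write $\eta=\eta_i$, $\ell_j=2^{j-m}\ell$, $\epsilon=\eta\ell_0$ and $\zeta=\lambda q^kU^kNc$. The choice of $\eta_i$ gives $\epsilon a_m\to\lambda q^k$. Let $w$ be the solution with the same datum and no program. Then $w(t')=\eta e^{t'\Delta}g_i+O(\eta^2)$ in $X_\C$, and $y=v-w$ solves \eqref{inner} with $y(0)=0$.

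\step{Linear amplification}
Put $y_j=(S_{\ell_j}y)(1)$ and $w_j=S_{\ell_j}w$. Then
\[
y_0=J_-w_0+O(\epsilon^2),\qquad y_{j+1}=\Psi(y_j,w_j),\qquad\|w_j\|_\infty\le C\epsilon2^j .
\]
For fixed $j$, $w_j/\epsilon\to2^jc$ locally uniformly. Consider the linear approximation
\[
y_j^{\rm lin}=K^jJ_-w_0+\sum_{l<j}K^{j-1-l}Jw_l .
\]
Its $l$-th summand is bounded by $C\epsilon a_jq^{-l}$. Therefore $\|y_j^{\rm lin}\|\le C\epsilon a_j\le C\rho^{j-m}$. By \eqref{jordan} and dominated convergence, $y^{\rm lin}_{m-n}\to K^{-n}\zeta$ for each fixed $n$.

\step{Nonlinear correction}
Suppose that $\|y_l-y_l^{\rm lin}\|\le\rho^{l-m}$ for $l<j$. Since $\|w_l\|_\infty\le C\rho^{l-m}$, formula \eqref{Psi} gives
\[
\|y_j-y_j^{\rm lin}\|\le Ca_j\rho^{-2m}+C\sum_{l<j}a_{j-1-l}\,\rho^{2(l-m)}\le C\rho^{2(j-m)} .
\]
By induction this holds for $j\le m-n_1$, with $n_1$ independent of $i$. Define
\[
e_n=\limsup_i\|y_{m-n}-\mY(K^{-n}\zeta)\|,
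\]
using the norm from the proof of Lemma~\ref{lem:Y}. We have shown that $e_n\le C\rho^{-2n}$ for $n\ge n_1$. Also $\|w_{m-n}\|_\infty\le C\eta\ell\to0$, so $e_{n-1}\le\rho^{3/2}e_n$ for large $n$. Together these force $e_n=0$ for large $n$, and then for all $n\ge0$ by continuity of $\Psi$.

It follows that $S_\ell y\to Y$ in $X_\C$, locally uniformly for positive times. We also have $\|y_j\|\le C\rho^{j-m}$ for all $j\le m$. This gives $\|(S_\ell y)(t')\|_2\le Ct'^{1/4}+o(1)$ for $t'\le1$, and $\|y\|\le C/\ell$ up to time $6\ell^2$.

Apply Lemma~\ref{lem:decay} to $S_\ell y$, with $T=t/\ell^2$ and $\delta\le C|\zeta|+o(1)$. Its hypothesis on the outer flow holds because $T^{3/4}\|S_\ell w\|_\infty\le C\eta\ell^{-1/2}\to0$. We obtain existence on $[0,t]$, the bound on $v$, and $\|y\|\le C\ell^3$ on $[t/2,t]$.

\step{Emission}
Write $y(t)$ as the Duhamel integral of the stress in \eqref{inner}. The interval $[t/2,t]$ contributes $O(\eta^2)$. On $[0,t/2]$, the terms $w\odot y$ and $b\odot w$ have $L^1_{t,x}$ norms $O(\eta\ell^{1/2})$ and $O(\eta\ell^4)$. They contribute $o(\eta)$.

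The remaining stress on $[0,t/2]$ has the form $\ell^{-2}G_i(t'/\ell^2,x/\ell)$. By the bounds above and dominated convergence, $G_i\to b^{(\infty)}\odot Y+Y\otimes Y$ in $L^1_{t,x}$. The map $(t',x')\mapsto(E_{t-t'}A)(\cdot-x')$ is bounded and continuous into $X_\C$ for $t'\le t/2$. Hence this stress contributes $\ell^3(E_t\sigma(\zeta)+o(1))$. Since $\ell^3=\lambda^3\eta$, the result follows.
\end{proof}

A device may be translated and transformed by $O\in O(3)$, which changes its response to $c\mapsto O\sigma_{k,\lambda}(O^Tc)O^T$. These functions, for all choices of $b_\pm$, $k$, $\lambda$ and $O$, are the \emph{elementary responses}. We assign to each the \emph{price} $\Gamma_\pm\lambda^{1/2}$. By \eqref{cost}, the cost of the device is at most $\eta_i^{1/6}$ times its price.

\subsection{Nondegeneracy}
We know nothing about $N_0$ except that it is nonzero. The freedom in $b_\pm$ compensates for this. Let $\sigma^{(1)}$ and $\sigma^{(2)}$ be the linear and quadratic Taylor terms of $\sigma$. They depend only on $b_+$, while $N$ depends only on $b_-$.

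\begin{lemma}\label{lem:nondeg}
As $b_\pm$ vary, the maps $\sigma^{(1)}\circ N$ span the space of linear maps $\R^3\to\Sym$. For some choice of $b_\pm$, the map $Q=\sigma^{(2)}\circ N$ is nonzero.
\end{lemma}

\begin{proof}
A \emph{kick} by $h\in\mD$ is the program $\tau^{-1}\mathbf 1_I(t)h$, where $|I|=\tau$. To differentiate along a kick means to differentiate in this direction and then let $\tau\to0$. Put $\mathcal A_hy=-\Pi\dv(h\odot y)$.

\step{Linear terms}
Differentiate at $b_\pm=0$, along a kick by $h$ just before time $1$ and a kick by $h'$ just after it. The derivative of $Nc$ is $-N_0(c\cdot\nabla h)$, and that of $\sigma^{(1)}\zeta$ is $\int(h'\odot\zeta)^\circ$. So the span contains the maps
\[
c\mapsto\int\big(h'\odot N_0(c\cdot\nabla h)\big)^\circ .
\]
If the span is a proper subspace, there are $A_1,A_2,A_3\in\Sym$, not all zero, such that $\sum_j\Pi A_jN_0\partial_jh=0$ for all $h\in\mD$.

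Every functional on $X$ is the sum of an $L^2$ function and a finite measure. Hence the finite-rank operator $N_0$ has a locally integrable kernel $n(\xi,\xi')=\Pi_\xi n(\xi,\xi')\Pi_{\xi'}$ in Fourier variables. With $A(\xi')=\sum_j\xi'_jA_j$, the identity above reads
\[
\Pi_\xi A(\xi')\,n(\xi,\xi')=0\quad\text{a.e.}
\]
A nonzero $A\in\Sym$ has rank at least two, so its adjugate is nonzero. The determinant of $\Pi_\xi A$ on $\xi^\perp$ is $\xi\cdot(\operatorname{adj}A)\xi/|\xi|^2$, which is nonzero for almost every $\xi$. Thus $n=0$, contradicting $N_0\ne0$.

\step{Quadratic term}
By the first part, we may fix $b_-$ and a real $c$ with $\zeta=Nc\neq0$. Suppose that $\sigma^{(2)}(\zeta)=0$ for every $b_+$. Let $Y_1$ and $Y_2$ be the terms of degree one and two in $\zeta$ of $Y$, and fix an invertible $A\in\Sym$. By \eqref{sigma}, the quantity
\[
\int_1^\infty\big(2\langle b_+,AY_2\rangle+\langle Y_1,AY_1\rangle\big)\,dt
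\]
does not depend on $b_+$.

From now on $Y_1$ and $Y_2$ are evaluated at time $2$. The field $Y_1$ lies in $\dot H^{-1}$, because it lies in $L^2$ and is the Duhamel integral of an integrable stress. Let $\mathcal M[y]$ be the symmetric gradient of $(-\Delta)^{-1}\Pi Ay$. For $b_+$ supported in $1\le t\le2$, differentiate along a kick by $h'$ just after time $2$. This gives
\[
0=2\langle h',AY_2\rangle+\langle\mathcal A_{h'}Y_1,(-\Delta)^{-1}\Pi AY_1\rangle=2\langle h',AY_2+\mathcal M[Y_1]Y_1\rangle .
\]
Differentiate this identity at $b_+=0$, along a kick by $h$ just before time $2$. We get
\begin{equation}\label{second}
\big\langle h',\,A\mathcal A_hY_2+\mathcal M[Y_1]\mathcal A_hY_1+\mathcal M[\mathcal A_hY_1]Y_1\big\rangle=0 .
\end{equation}
Here $Y_2$ is smooth, and $Y_1=e^\Delta\zeta$ is real-analytic and nonzero. The identity extends bilinearly to complex $h,h'$.

Let $\mathbf n$ be a unit vector, let $e,e'\perp\mathbf n$, and let $\chi,\chi'\in C_c^\infty$. Taking curls, we find divergence-free fields
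\[
h=\big(\chi e+O(\varkappa^{-1})\big)\exp(i\varkappa\mathbf n\cdot x),\qquad h'=\big(\chi'e'+O(\varkappa^{-1})\big)\exp(-i\varkappa\mathbf n\cdot x).
\]
As $\varkappa\to\infty$, we have $\mathcal A_hY_j=-i\varkappa(\mathbf n\cdot Y_j)h+O(1)$ in $L^2$. On the other hand, $\|\mathcal M[\mathcal A_hY_1]\|_2\le C\|h\odot Y_1\|_2=O(1)$. The terms of order $\varkappa$ in \eqref{second} show that, at every point and for every $\mathbf n$, the bilinear form
\[
(\mathbf n\cdot Y_2)A+(\mathbf n\cdot Y_1)\mathcal M[Y_1]
\]
vanishes on $\mathbf n^\perp$.

An invertible form on $\R^3$ does not vanish on a plane. At a point where $Y_1\ne0$, the choices $\mathbf n\perp Y_1$ therefore give $Y_2=-\beta Y_1$ for some number $\beta$. The remaining choices give $\mathcal M[Y_1]=\beta A$. Such points are dense, so $\mathcal M[Y_1]$ takes values in $\R A$, and its Fourier transform takes values in $\C A$. But the Fourier transform of a symmetric gradient has rank at most two. Hence $\mathcal M[Y_1]=0$ and $\Pi AY_1=0$. The determinant computed above then gives $Y_1=0$, a contradiction.
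\end{proof}

\begin{lemma}\label{lem:sums}
Every linear map $\R^3\to\Sym$, and every positive multiple of a rotated copy of $Q$, is a locally uniform limit on $\C^3$ of finite sums of elementary responses whose domains exhaust $\C^3$.
\end{lemma}
\begin{proof}
Fix $a>0$, and let $k\to-\infty$ with $U^k\to I$. If $\lambda^4q^k=a$, then $\lambda q^k\to0$ and $\sigma_{k,\lambda}\to a\sigma^{(1)}\circ N$. The reflection $O=-I$ changes the sign of this limit, so Lemma~\ref{lem:nondeg} gives all linear maps. If instead $2\lambda^5q^{2k}=a$, then again $\lambda q^k\to0$, and $\sigma_{k,\lambda}(c)+\sigma_{k,\lambda}(-c)\to aQ(c)$.
\end{proof}

\section{Networks of devices}\label{sec:net}

\subsection{Networks and gates}
A \emph{network} is a finite list of nodes $(t_j,x_j,\Sigma_j)$, with strictly increasing times, where each $\Sigma_j$ is a holomorphic map from an open subset of $\C^3$ to $\Sym_\C$. Given a \emph{background} $\omega(t,x)\in\C^3$, define readings $c_j$ and stresses $A_j$ recursively by
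\[
c_j=\omega(t_j,x_j)+\sum_{l<j}(E_{t_j-t_l}A_l)(x_j-x_l),\qquad A_j=\Sigma_j(c_j).
\]
The \emph{output} at a later time $t$ is $\sum_j(E_{t-t_j}A_j)(\cdot-x_j)$. A network \emph{accepts} a family of backgrounds if each $c_j$ stays in a compact subset of the domain of $\Sigma_j$. It is \emph{physical} if each $\Sigma_j$ is an elementary response. Its price is then the sum of their prices.

Since $E_tA$ is odd, nodes at the same spatial point do not influence each other's readings.

\begin{proposition}\label{prop:net}
Let $\mathcal U\subset X_\C$ be bounded. Suppose that a physical network, with times in $(1,3)$, accepts the backgrounds $e^{(t-1)\Delta}g$ for $g\in\mathcal U$. Let $b_i$ be the sum of the corresponding devices. For large $i$, the solutions of \eqref{mild} with $b=b_i$ and $v(1)=\eta_ig$ exist on $[1,\Lambda^2]$ and satisfy $\|v\|\le1/\eta_i$. Moreover, $\eta_i^{-1}v(\Lambda^2)-e^{(\Lambda^2-1)\Delta}g$ converges to the output at time $\Lambda^2$, uniformly for $g\in\mathcal U$.
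\end{proposition}
\begin{proof}
It suffices to treat a sequence $g_i\in\mathcal U$, along a subsequence for which all readings converge. Apply Proposition~\ref{prop:device} at each node in turn. At time $t_j$, the field $v/\eta_i$ is the sum of the background, the output of the earlier nodes, and a term that tends to zero in $X_\C$. The first two terms have uniformly bounded derivatives. So the hypothesis of Proposition~\ref{prop:device} holds with $c=\lim c_j$.
\end{proof}

Let $\Omega_R$ be the set of backgrounds on the ball of radius $1/R$ about the origin of $\R^4$ that satisfy $|\omega|\le R$ and $\Lip\omega\le R$.

\begin{definition}
A polynomial map $\Sigma:\R^3\to\Sym$ is a \emph{gate} if there are physical networks $\mathcal N_n$, with nodes tending to $(0,0)$, that have the following property. For all $R,t>0$, the network $\mathcal N_n$ accepts $\Omega_R$ for large $n$, and its output at time $t$ converges in $X_\C$ to $E_t\Sigma(\omega(0,0))$, uniformly on $\Omega_R$. We let $\mathcal G$ be the set of $\Sigma$ such that $a\Sigma$ is a gate for every $a>0$.
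\end{definition}

\begin{proposition}\label{prop:poly}
Every polynomial map $P:\R^3\to\R^3$ with $P(0)=0$ has the form $L\Sigma$ with $\Sigma\in\mathcal G$.
\end{proposition}

\begin{proof}
Nodes placed at $x=0$, at distinct times close to $0$, add their responses. Lemma~\ref{lem:sums} and a diagonal argument therefore show that $\mathcal G$ contains all linear maps and all rotated copies of $Q$.

A network whose nodes carry gates can be approximated by physical networks, by replacing each node with a translate of the corresponding $\mathcal N_n$. Indeed, outputs solve the heat equation, so their convergence in $X_\C$ implies convergence of all derivatives at later times. By induction, the background seen by each subnetwork is uniformly Lipschitz near its node, and its value there converges to the correct reading.

Let $\Sigma_1,\Sigma_2\in\mathcal G$ and $a>0$, and let $r\to0$. The networks with nodes $(0,0,a\Sigma_1)$ and $(r,0,a\Sigma_2)$ show, by another diagonal argument, that $\Sigma_1+\Sigma_2\in\mathcal G$. Next take the nodes
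\[
(-r^2,-rx_*,r^4\Sigma_1),\qquad(0,0,a\Sigma_2).
\]
By \eqref{Escale}, the second reading converges to $c+L\Sigma_1(c)$, where $c=\omega(0,0)$. The output of the first node at any fixed positive time tends to zero. Hence $\Sigma_2\circ(I+L\Sigma_1)\in\mathcal G$.

Consequently $\mathcal F=L\mathcal G$ contains all linear maps and is closed under addition. It is closed under composition, because $P_1\in\mathcal F$ implies $P_1-I\in\mathcal F$. Rotations act irreducibly on $\Sym$, so $\mathcal F$ contains a nonzero homogeneous quadratic map. Composing it with linear maps of rank one gives $(c_1^2,0,0)\in\mathcal F$.

The scalar polynomials $g$ with $(g,0,0)\in\mathcal F$ thus form a vector space that contains the linear forms and is closed under squaring. By polarization, it contains all polynomials vanishing at $0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}
\begin{proof}
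The order of the choices below is essential.

\step{The last layer and the radius}
Put $P_0(c)=(F(c_1,c_2),0)$. Apply Lemma~\ref{lem:sums} to the linear map $c\mapsto T_0(c_1,c_2)$. We obtain a finite sum $\Sigma_0$ of elementary responses, each defined on $\{c\in\C^3:|c|\le3\}$, such that $\mathcal E\Sigma_0(P_0(c))$ is within $\delta/3$ of $\iota F(c_1,c_2)$ in $C^2(\R^3)$. Let $\Gamma_0$ be the total price of these responses, and set
\[
R=\max\{2C_0,\ C_*(\Gamma_0+2)^6\}.
\]

\step{The polynomial}
Approximate $P_0$ in $C^2$, on the real ball $|c|\le R$, by a polynomial $P$ with $P(0)=0$. We may arrange that $|P|<2$ on this ball and that
\[
\|\mathcal E\Sigma_0\circ P\circ\Phi-\iota\circ F\circ\phi\|_{C^2(B_R)}\le2\delta/3 .
\]
Let $\mathcal U$ be the $r_1$-neighborhood of $B_R$ in $X_\C$, where $r_1\le1$ is so small that $|P\circ\Phi|\le2$ on $\mathcal U$. By Cauchy's estimates, it is enough to make $\mR$ arbitrarily close to $H+\mathcal E\Sigma_0\circ P\circ\Phi$ in the supremum norm on $\mathcal U$.

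\step{Shrinking the computation}
By Proposition~\ref{prop:poly}, there is a physical network, with times less than $1$, that accepts the constant backgrounds $c\in\C^3$ with $|c|\le R+1$, and whose output at the point $(1,x_*)$ is as close as we wish to $P(c)-c$. Fix such a network.

Let $j\to\infty$ with $U^j\to I$, and put $r=q^{-3j/4}$. Move each node from $(t,x)$ to
\[
\big(2+r^2(t-1),\ x_0+r(x-x_*)\big),
\]
and replace its parameters $(k,\lambda)$ by $(k+j,\lambda q^{-j})$. By \eqref{elem}, the domain of its response is unchanged, and
\[
\sigma_{k+j,\lambda q^{-j}}=r^4\big(\sigma_{k,\lambda}+o(1)\big)
\]
on compact subsets. Consider the backgrounds $e^{(t-1)\Delta}g$ with $g\in\mathcal U$. By \eqref{Escale}, the readings converge uniformly to those of the original network in the constant background $\Phi g$. For large $j$, the total field at $(2,x_0)$ is therefore close to $P(\Phi g)$. At the same time, both the price and the output at time $\Lambda^2$ tend to zero. Fix a large $j$ for which the price is at most $1$.

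Now add the responses that make up $\Sigma_0$ as nodes at $x_0$, at distinct times sufficiently close to $2$. Their readings lie in $|c|\le3$ and are close to $P(\Phi g)$. The resulting physical network has price at most $\Gamma_0+1$. Its output at time $\Lambda^2$, rescaled by $S_\Lambda$, is as close as we wish to $\mathcal E\Sigma_0(P(\Phi g))$.

\step{The program}
Apply Proposition~\ref{prop:net}. Take $\eta=\eta_i$ with $i$ large, and put $\gamma=(\Gamma_0+2)\eta^{1/6}$. Then $\gamma\le\gamma_0$, $\Gamma(b_i)<\gamma$ and $C_*\gamma^6\le R\eta$. Finally, mollify $b_i$ in time. The variation does not increase, and the other two terms of the cost converge. The mollified programs converge in $L^4L^\infty$, so the RG operators converge uniformly on $\mathcal U$. A sufficiently fine mollification is the required $b$.
\end{proof}

\section{The RG attractor}\label{sec:att}

\subsection{Choice of the force}
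Given $s$, put $\epsilon_0=1/(100C_0)$. Choose $\Lambda\ge\Lambda_0$, and then an integer $d$, such that
\begin{equation}\label{param}
2C_0\Lambda^{-1/2}\le\epsilon_0/3,\qquad d\ge8\Lambda^{7(s+2)} .
\end{equation}
From now on all velocity fields are real, and we identify $\R^2$ with $\C$. Let $p_j=(j-1)/(4d)$ and $D_j=\{|p-p_j|\le0.9d^{-2}\}$ for $1\le j\le d$. Take a smooth map $F$ with $|F|\le1$ and
\[
F(p)=d^2(p-p_j)\ \text{ on }D_j,\qquad|F|\ge0.9\ \text{ off }\textstyle\bigcup_jD_j,\qquad F(p)=(p/|p|)^d\ \text{ for }|p|\ge\frac12 .
\]
To construct it, interpolate the modulus between $0.9$ and $1$, and take the phase to be $e^{i\beta(p)}\prod_j\frac{p-p_j}{|p-p_j|}$. A suitable smooth real function $\beta$ exists because the winding numbers agree near each $D_j$ and on $|p|\ge\frac12$.

Apply Theorem~\ref{thm:real} with $\delta=\epsilon_0/3$, and define $f$ by \eqref{force}. Constants may now depend on $f$. The number $\vartheta\in(0,1)$ depends only on $f$ and may increase from line to line. Set
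\[
B=B_{2C_0},\qquad\mT=\{v\in X:\|v\|<2C_0,\ \tfrac34<|\phi v|<\tfrac54\}.
\]

A map $\mR'$ is \emph{admissible} if $\|\mR'-\mR\|_{C^2(B_R)}\le\epsilon_0/3$. By \eqref{heat} and \eqref{param}, an admissible map has the form
\begin{equation}\label{adm}
\mR'v=\iota F(\phi v)+r(v),\qquad\|r\|_{C^2(B)}\le\epsilon_0,
\end{equation}
and satisfies $\|\mR'v\|\le C_0+\epsilon_0+\Lambda^{-1/2}\|v\|$ on $B_R$. It therefore preserves $B_R$ and $B$, and there is $n_0$ such that any $n_0$ admissible maps send $B_R$ into $B$. Moreover,
\begin{equation}\label{trap}
v\in B,\quad\phi v\notin\textstyle\bigcup_jD_j\quad\Longrightarrow\quad0.89\le|\phi\mR'v|\le1.01,\quad\|\mR'v\|\le C_0+\epsilon_0 .
\end{equation}
In particular, $\overline{\mR'(\mT)}\subset\mT$.

\subsection{Hyperbolicity}
We lift a point $v\in\mT$ to $(\theta,v)$, where $\theta$ is an argument of $\phi v$. An admissible map then lifts to
\[
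\Theta(\theta,v)=d\theta+\arg\big(1+e^{-id\theta}\phi r(v)\big),\qquad\mathcal V(\theta,v)=\iota(e^{id\theta})+r(v).
\]
These formulas define a map of the whole convex set $\R\times B$ into itself. Adding $2\pi$ to $\theta$ adds $2\pi d$ to $\Theta$ and leaves $\mathcal V$ unchanged. The second derivatives are uniformly bounded, and
\begin{equation}\label{der}
\begin{gathered}
|\Theta-d\theta|\le\tfrac1{50},\qquad|\partial_\theta\Theta-d|\le\tfrac d{50},\qquad\|\partial_v\Theta\|\le2\epsilon_0,\\
\|\partial_\theta\mathcal V\|\le C_0d,\qquad\|\partial_v\mathcal V\|\le\epsilon_0 .
\end{gathered}
\end{equation}
It follows that the cone $\|\delta v\|\le2C_0|\delta\theta|$ of differences is preserved. Inside it, $\delta\theta$ is multiplied by a factor in $[0.9d,1.1d]$.

Fix a sequence of admissible maps, applied at steps $0,1,2,\dots$. A finite sequence is extended by repeating $\mR$. For a point $x=(\theta,v)$ at step $j$, let $\theta^{(n)}$ be its angle $n$ steps later, and define
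\[
h_j(x)=\lim_{n\to\infty}d^{-n}\theta^{(n)} .
\]
By \eqref{der}, the limit is uniform and $|h_j-\theta|\le\frac1{50}$. The value of $h_{j+1}$ at the image of $x$ is $d\,h_j(x)$. Adding $2\pi$ to $\theta$ adds $2\pi$ to $h_j$.

\begin{lemma}\label{lem:stable}
If $h_j(x)=h_j(\bar x)$, then the images of $x$ and $\bar x$ after $n$ steps are within distance $C10^{-n}$. On a graph $v=g(\theta)$ with $\Lip g\le2C_0$, the function $h_j$ is strictly increasing.
\end{lemma}
\begin{proof}
If $h_j(x)=h_j(\bar x)$, the two angles stay within $\frac1{25}$ of each other. A nonzero difference in the cone would grow without bound. So $2C_0|\delta\theta|\le\|\delta v\|$ at every step. Denote the next difference by a prime. Then \eqref{der} gives
\[
0.98d|\delta\theta|\le\frac{\|\delta v'\|}{2C_0}+2\epsilon_0\|\delta v\|,\qquad\|\delta v'\|\le C_0d|\delta\theta|+\epsilon_0\|\delta v\| .
\]
Hence $\|\delta v'\|\le\|\delta v\|/10$. On a graph, a positive difference of angles grows without bound, which proves the second claim.
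\end{proof}

\subsection{Loss of memory}
We use standard pairs, as in \cite{Dol}, and the coupling for chains with complete connections, as in \cite{BFG}. We give the argument in full because our maps are infinite-dimensional, need not be invertible, and change with the step.

A \emph{pair} consists of a curve $g:I\to\mT$ on a compact interval, with $\arg\phi g(\theta)=\theta\bmod2\pi$ and $\|g'\|\le2C_0$, together with a positive probability density $\varrho$ on $I$. We identify it with the measure $g_\#(\varrho\,d\theta)$. Its \emph{size} is the largest of
\[
\mathsf k=\Lip g',\qquad\mathsf l=\Lip\log\varrho,\qquad\sup\varrho .
\]

\begin{proposition}\label{prop:memory}
Consider two pairs of size at most $(d/2)^m$, and any sequence of at least $2m$ admissible maps. The images of the two pairs are within distance $C\vartheta^m$. Each image gives mass at most $C(|J|+\vartheta^m)$ to the set $\{\arg\phi v\in J\}$, for every arc $J$.
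\end{proposition}

\begin{proof}
We may assume that $m$ is large.

\step{Full pairs}
The image of a pair is a pair. Its angle is $\chi(\theta)=\Theta(\theta,g(\theta))$, and its slope is
\begin{equation}\label{slope}
\frac{\partial_\theta\mathcal V+\partial_v\mathcal V\,g'}{\chi'},\qquad\chi'=\partial_\theta\Theta+\partial_v\Theta\,g'\in[0.9d,1.1d].
\end{equation}
By \eqref{der}, the new slope is a Lipschitz function of the base point and a $\frac12$-Lipschitz function of $g'$. The new density is $\varrho/\chi'$. Thus
\[
\mathsf k_{\rm new}\le\frac{C+\mathsf k}{0.9d},\qquad\mathsf l_{\rm new}\le\frac{\mathsf l+C+C\mathsf k}{0.9d},\qquad\sup\varrho_{\rm new}\le\frac{\sup\varrho}{0.9d}.
\]
So there are constants $\mathsf k_*,\mathsf l_*$ such that the bounds $\mathsf k\le\mathsf k_*$ and $\mathsf l\le\mathsf l_*$ are preserved, and hold for our pairs after $m$ steps.

Call a pair with these bounds \emph{full} at step $j$ if $h_j$ maps its curve onto $[0,2\pi]$. Its interval has length between $6$ and $7$, so its density is bounded above and below. Cut its image at the points where $h_{j+1}\in2\pi\Z$, and translate the pieces by multiples of $2\pi$. This writes the image as a mixture of $d$ full pairs, which we label $0,\dots,d-1$. Each has weight at least a constant $c>0$.

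Cut our two pairs in the same way after $m$ steps. Each becomes a mixture of full pairs and two end pieces. The end pieces have mass at most $14(d/2)^m(0.9d)^{-m}$. This proves the bound for arcs. It remains to compare two full pairs.

\step{Common labels}
Suppose that two full pairs follow the same $n$ labels. Match the points $x$ and $\bar x$ of the resulting curves that have equal values of $h$. Their ancestors $x_l$ and $\bar x_l$, for $0\le l\le n$, also have equal values of $h$. By Lemma~\ref{lem:stable}, they are within distance $C10^{-l}$. By \eqref{slope}, the slopes at these points differ by at most $C2^{-l}$, and so do the values of $\log\chi'$.

For two points $x,y$ on the first curve,
\[
\log\frac{\varrho(x)}{\varrho(y)}=\log\frac{\varrho_0(x_0)}{\varrho_0(y_0)}-\sum_{l<n}\log\frac{\chi'(x_l)}{\chi'(y_l)} .
\]
The angles of $x_l$ and $y_l$ differ by at most $7(0.9d)^{l-n}$. So the first term and the terms with $l\le n/2$ sum to $O(2^{-n/2})$. The sum of the remaining terms differs by $O(2^{-n/2})$ from its counterpart on the second curve.

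Both densities are log-Lipschitz and have mass one, and matched points are within $C10^{-n}$. It follows that $\|\varrho-\bar\varrho\|_{L^1(\R)}\le C2^{-n/2}$. Hence the two measures are within $C2^{-n/2}$ of each other, and so are the laws of the next label.

\step{Coupling}
Choose the labels of the two pairs at random according to their weights, using a maximal coupling at each step. After $n$ consecutive agreements, the next labels agree with conditional probability at least $\max\{c,1-C2^{-n/2}\}$. Thus, whatever the past, a run of agreements is infinite with probability at least some $c'>0$, and has finite length $n$ with probability at most $C2^{-n/2}$.

For some $\beta>1$, the conditional expectation of $\beta^{\text{length}+1}\mathbf 1_{\{\text{length}<\infty\}}$ is therefore bounded by a constant less than $1$. Summing over the number of runs shows that the time of the last disagreement has an exponential tail. So after $n\ge m$ steps, the last $n/2$ labels agree with probability at least $1-C\vartheta^n$. The previous step finishes the proof.
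\end{proof}

Let $\nu_0$ be the uniform pair on the circle $g(\theta)=\iota(e^{i\theta})$, $0\le\theta\le2\pi$. All its images under admissible maps are pairs of bounded size. For admissible maps $\mR_1,\mR_2,\dots$, Proposition~\ref{prop:memory} therefore shows that the following limit exists:
\begin{equation}\label{pull}
\mu_k=\lim_{n\to\infty}(\mR_{k+1}\circ\dots\circ\mR_n)_\#\nu_0 .
\end{equation}
The $n$-th term is within $C\vartheta^{n-k}$ of $\mu_k$. Under $\mu_k$, the angle $\arg\phi v$ has a bounded density, so $\mu_k$ has no atoms.

\subsection{Proof of Theorem~\ref{thm:A}}
\begin{proof}
(i) Let $u$ be a Leray solution. Apply Proposition~\ref{prop:apriori} to $S_{\Lambda^{-n}}u$ for each $n\in\Z$. By Theorem~\ref{thm:real}, we get $v_n\in B_R$, and $u$ is the mild solution determined by $v_n$ on $[\Lambda^{-2n},\Lambda^{-2n+2}]$. Hence $v_{n-1}=\mR v_n$ and $v_n=\mR^{n_0}v_{n+n_0}\in B$, and the orbit determines $u$.

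Conversely, an orbit in $B$ defines a solution that is smooth for $t>0$ and satisfies $\|u(t)\|_2\le Ct^{1/4}$. The integral equation and the energy equality hold from every positive time, and hence also from time $0$.

(ii) For the constant sequence $\mR$, the function $h=h_j$ does not depend on $j$. It defines a continuous map $\mT\to\R/2\pi\Z$ with $h\circ\mR=d\,h$. So $(v_n)\mapsto(h(v_n))$ sends orbits in $\mT$ continuously to the solenoid. This map is injective by Lemma~\ref{lem:stable}.

Given $(\alpha_n)$ in the solenoid, let $x(\alpha_n)$ be the point of the circle $\iota(e^{i\theta})$ at which $h=\alpha_n$. By Lemma~\ref{lem:stable}, $\mR^{n-k}x(\alpha_n)$ converges as $n\to\infty$, uniformly over the solenoid. The limits form an orbit in $\mT$ and provide a continuous inverse. Rescaling $u$ by $\Lambda$ shifts the index in \eqref{states}.

(iii) Let $\mu_*$ be the limit \eqref{pull} for the constant sequence $\mR$. It is invariant, atomless, and carried by $\overline{\mR(\mT)}\subset\mT$. Take the plane $\iota(\R^2)$, and write points of $\mT$ as $v'+\iota(re^{i\theta})$ with $\phi v'=0$. Conditionally on $v'$ and $r$, the measure $\nu$ has a density in $\theta$ on an open subset of a circle. This density can be approximated in $L^1$ by mixtures of uniform densities on compact arcs in that subset. These are pairs of finite size, so Proposition~\ref{prop:memory} and dominated convergence give $\mR^n_\#\nu\to\mu_*$.
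\end{proof}

\section{The zero-noise limit and its universality}\label{sec:noise}

\subsection{The RG operator with noise}
In this section the constants $c,C$ may depend on the law of $W$. The variable $Z=\sup_{0<t\le1}t^{-1/3}\|W(t)\|_{H^4}$ is integrable. Integration by parts gives $\|z(t)\|_{H^2}\le C\eps Zt^{1/3}$. Hence $z_n=S_{\Lambda^{-n}}z$ satisfies
\begin{equation}\label{zn}
\|z_n(t)\|_{H^2}\le C\eps Z\Lambda^{-n/6},\qquad n\ge0,\quad t\le\min\{\Lambda^2,\Lambda^{2n}\}.
\end{equation}
For $n\ge1$, put
\[
\psi_n(t)=\eta^{-1}\big(z_n(t)-e^{(t-1)\Delta}z_n(1)\big),\qquad1\le t\le\Lambda^2 .
\]
This path depends only on the increments of $W$ in $[\Lambda^{-2n},\Lambda^{-2n+2}]$.

Let $\mR(v;\psi)$ be the RG operator computed with $g=\eta(e^{(t-1)\Delta}v+\psi)$ in \eqref{mild}. There is $\psi_*>0$ such that, for $\|\psi\|_{C_tX}\le\psi_*$, this map is admissible and has bounded first and second derivatives in $(v,\psi)$. Define
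\[
\mR_n=\mR(\cdot\,;\psi_n)\ \text{ if }\|\psi_n\|\le\psi_*,\qquad\mR_n=\mR\ \text{ otherwise}.
\]
Let $\mu_k$ be the random measures \eqref{pull} associated with these maps. They are functions of $W$.

\begin{lemma}\label{lem:kick}
For each unit vector $e\in\R^2$ there is a path $\psi^e$, with $c\le\|\psi^e\|\le C$, such that
\[
\|\partial_\psi\mR(v;\psi)\psi^e-\iota e\|\le\tfrac1{50}\qquad\text{for }v\in B,\ \|\psi\|\le\psi_* .
\]
For large $n$ we can write $\psi_n=a\xi\psi^e+\psi^\perp$, where $\xi$ is a standard Gaussian variable independent of $\psi^\perp$, both depend only on the increments of $W$ in $[\Lambda^{-2n},\Lambda^{-2n+2}]$, and
\[
c\,\eps\Lambda^{-n(s+1)}\le a\le C\Lambda^{-n/6}.
\]
\end{lemma}
\begin{proof}
Choose $h_e\in\mD$, linear in $e$, with $\|S_\Lambda h_e-\iota e\|\le\frac1{100}$. Let $\psi^e$ solve the heat equation with zero datum and source $\beta^{-1}\mathbf 1_Ih_e$, where $I=[\Lambda^2-\beta,\Lambda^2]$. Then $\psi^e$ is bounded, vanishes before $I$, and satisfies $\psi^e(\Lambda^2)\to h_e$ as $\beta\to0$. The integral term in the linearization of \eqref{mild} is $O(\beta^{1/2})$. A small $\beta$ gives the first claim.

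Adding $\psi^e$ to $\psi_n$ amounts to adding to $\dot W$ the field
\[
\mathsf h(t,x)=\eps^{-1}\eta\Lambda^{3n}\beta^{-1}\mathbf 1_I(\Lambda^{2n}t)\,h_e(\Lambda^nx).
\]
Since $W$ has order $s$, we have $\|\mathsf h\|_{L^2_t\mathcal H}\le C\eps^{-1}\Lambda^{n(s+1)}$ for large $n$. Take $a=\|\mathsf h\|_{L^2_t\mathcal H}^{-1}$ and $\xi=a\int\langle\mathsf h,dW\rangle_{\mathcal H}$. The upper bound on $a$ follows from $\E\|a\xi\psi^e\|\le\E\|\psi_n\|$ and \eqref{zn}.
\end{proof}

Let $\mathcal F_m$ be the $\sigma$-algebra generated by the increments of $W$ after time $\Lambda^{-2(5m-1)}$.

\begin{proposition}\label{prop:noise}
Let $\Lambda^{-7(m+1)}\le\eps\le1$. Let $\hat v_{6m+1}$ be any $B$-valued random variable that is measurable with respect to the filtration at time $\Lambda^{-2(6m+1)}$, and define $\hat v_{n-1}=\mR_n\hat v_n$. Then, for $0\le k\le m$, almost surely
\[
\dist\big(\Law(\hat v_k\,|\,\mathcal F_m),\mu_k\big)\le C\vartheta^m .
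\]
\end{proposition}

\begin{proof}
We may assume that $m$ is large. We use Lemma~\ref{lem:kick} twice, at $n=6m+1$ and at $n=5m$. In both cases \eqref{param} gives
\begin{equation}\label{abound}
a^{-1}\le C(d/8)^m .
\end{equation}
Outside an event of probability $C\vartheta^m$, we have $|\xi|\le m$ and $\|\psi^\perp\|+am\|\psi^e\|\le\psi_*$. We condition on the past and on such a $\psi^\perp$. Then $\xi\mapsto\hat v_{n-1}$ is a curve on $[-m,m]$ with
\begin{equation}\label{curve}
\|\partial_\xi\hat v_{n-1}-a\,\iota e\|\le a/50,\qquad\|\partial^2_\xi\hat v_{n-1}\|\le Ca^2 .
\end{equation}

\step{Entering the trapping region}
Take $n=6m+1$ and $e=1$, and condition also on the later noise. By \eqref{curve}, two points of the curve satisfy
\[
\|\delta v\|\le2C_0|\phi\,\delta v|,\qquad|\phi\,\delta v|\ge a|\delta\xi|/2 .
\]
Suppose that $\phi$ sends both points into the same disc $D_j$. By \eqref{adm}, the next map preserves the first inequality and multiplies $|\phi\,\delta v|$ by at least $d^2/2$.

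Therefore the set of $\xi$ for which $\phi\hat v_{6m},\dots,\phi\hat v_{5m+1}$ lie in $m$ prescribed discs has diameter at most $Ca^{-1}(2/d^2)^m$. There are $d^m$ such prescriptions. By \eqref{abound}, their total probability is at most $C4^{-m}$. Now \eqref{trap} gives $\hat v_{5m}\in\mT$ with probability at least $1-C\vartheta^m$.

\step{Creating a pair}
Take $n=5m$, and condition on the past, with $\hat v_{5m}\in\mT$. Then $p=F(\phi\hat v_{5m})$ is a unit vector, and we choose $e=ip$. By \eqref{adm}, $\phi\hat v_{n-1}$ lies within $\frac1{100}$ of $p$. By \eqref{curve}, its argument $\theta$ satisfies $0.9a\le\partial_\xi\theta\le1.1a$.

The curve is thus a graph over $\theta$, with slope at most $2C_0$ and $\mathsf k\le C$. The Gaussian law of $\xi$, conditioned on $[-m,m]$, gives a density with $\sup\varrho\le C/a$ and $\mathsf l\le Cm/a$. By \eqref{abound}, this is a pair of size at most $(d/2)^m$.

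\step{Conclusion}
We have shown that the law of $\hat v_{5m-1}$ is within $C\vartheta^m$, in total variation, of a mixture of such pairs. This variable is independent of $\mathcal F_m$. The maps $\mR_{5m-1},\dots,\mR_{k+1}$ are $\mathcal F_m$-measurable, and there are at least $2m$ of them. Compare each pair with $\nu_0$ by Proposition~\ref{prop:memory}, and use \eqref{pull}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B} (i)}
\begin{proof}
We may assume that $\eps$ is small. Let $m$ be the largest integer with $\Lambda^{7m}\le1/\eps$. Let $G=\{\eps Z\le c\}$ with $c$ small, so that $\mathbb P(G^c)\le C\eps$.

For $0\le n\le7m$, the datum and the force error of $S_{\Lambda^{-n}}u^\eps$ have total norm at most $\Lambda^{n/2}\eps\le\eps^{1/2}$. The force error vanishes after time $\Lambda^{2n}\eps^3\le\eps$. By \eqref{zn}, Proposition~\ref{prop:apriori} applies on $G$, and $\|\psi_n\|\le\psi_*$ there for $n\ge1$. Thus, on $G$, we have $v_n\in B_R$ and $v_{n-1}=\mR_nv_n$ for $1\le n\le7m$. In particular $v_{6m+1}\in B$.

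Set $\hat v_{6m+1}=v_{6m+1}$ if this state lies in $B$, and $\hat v_{6m+1}=0$ otherwise. Then $\hat v_k=v_k$ on $G$ for $k\le m$, and Proposition~\ref{prop:noise} applies.

The maps $\mR_n$ are uniformly Lipschitz, and $\sup_B\|\mR_n-\mR\|\le C\eps Z$. Truncating \eqref{pull} after $j$ maps gives
\[
\dist(\mu_k,\mu_*)\le C\vartheta^j+CM^j\eps Z,
\]
where $M>1$ depends only on $f$.

For $v\in B$, let $\mathcal S_kv$ be the deterministic solution on $[\Lambda^{-2k},1]$ whose $k$-th state is $v$, extended by zero to earlier times. After increasing $M$, the map $\mathcal S_k$ is $CM^k$-Lipschitz into $L^2((0,1)\times\R^3)$. On $G$, the energy inequality and the Lipschitz dependence on the paths $\psi_n$ give
\[
\|u^\eps-\mathcal S_k\hat v_k\|_{L^2_{t,x}}\le C\Lambda^{-k}+CM^k\eps Z .
\]
Similarly, $(\mathcal S_k)_\#\mu_*$ is within $C\Lambda^{-k}$ of $\mathbb P_*$. For $j,k\le m$, we conclude that
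\[
\dist(\Law u^\eps,\mathbb P_*)\le C\big(\Lambda^{-k}+M^k\vartheta^j+M^{k+j}\eps\big).
\]
Take $j=\lfloor c_1m\rfloor$ and $k=\lfloor c_2m\rfloor$, where $0<c_2\ll c_1\ll1$ depend only on $f$. The right-hand side is then at most $C\eps^\kappa$, with $\kappa>0$ depending only on $f$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B} (ii)}
\begin{proof}
Fix $\eps$, and let $G_k=\{\eps Z\Lambda^{-k/6}\le c\}$ for $k\ge0$. These events belong to $\sigma(W)$ and increase to an event of full probability. On $G_k$, Proposition~\ref{prop:apriori} applies at every scale $n\ge k$. Hence, on $G_k$, we have $v_n\in B$ for $n\ge k$ and $v_{n-1}=\mR_nv_n$ for $n>k$.

For every large $m$, define $\hat v^{(m)}$ as in part (i). Let $\varphi$ be a bounded Lipschitz function on $B$. Proposition~\ref{prop:noise} gives
\[
\E\big[\Xi\,\varphi(\hat v^{(m)}_k)\big]\to\E\big[\Xi\,\mu_k(\varphi)\big],\qquad m\to\infty,
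\]
for every bounded $\Xi$ that is measurable with respect to some $\mathcal F_{m_0}$. The $\sigma$-algebras $\mathcal F_m$ increase to $\sigma(W)$. By approximation in $L^1$, the same convergence holds for all bounded $\sigma(W)$-measurable $\Xi$. Since $\hat v_k^{(m)}=v_k$ on $G_k$, we obtain
\[
\Law(v_k\,|\,W)=\mu_k\quad\text{on }G_k .
\]

Let $k_0$ be the first index for which $G_{k_0}$ occurs, and put $\tau=\Lambda^{-2k_0}$. Then $\mathbb P(\tau<1)=\mathbb P(G_0^c)\le C\eps$. For each $k\ge k_0$, the solution on $[\Lambda^{-2k},\tau]$ is a fixed function of $(v_k,W)$. Its conditional law given $W$ therefore does not depend on the choice of solution. Letting $k\to\infty$ completes the proof.
\end{proof}

\end{document}
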